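\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Mat}{\mathbb M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{The Peterson--Thom conjecture for free product II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M=M_1*_BM_2$ be the amalgamated free product of two Connes embeddable tracial von Neumann algebras over a finite dimensional subalgebra. We prove that every subalgebra of $M$ with vanishing $1$-bounded entropy decomposes into an amenable piece and two pieces which embed into $M_1$ and $M_2$. It follows that the Peterson--Thom and coarseness conjectures, known for free group factors, hold in $M$ relative to $M_1$ and $M_2$. We also show that the Peterson--Thom property passes to free products of Connes embeddable II$_1$ factors, and we obtain a Kurosh type theorem for all non-amenable II$_1$ factors of entropy zero, a class which contains strongly solid factors.
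\end{abstract}

\maketitle

\section{Introduction}

A tracial von Neumann algebra has the \emph{Peterson--Thom property} if any two amenable von Neumann subalgebras with diffuse intersection generate an amenable algebra. J.~Peterson and A.~Thom conjectured that the free group factors $L(\mathbb F_n)$ have this property \cite{PT11}. Their conjecture belongs to a line of indecomposability results which starts with the absence of Cartan subalgebras in $L(\mathbb F_n)$ \cite{Vo96} and continues with strong solidity \cite{OP10}. B.~Hayes reduced it to a statement about tensor products of random matrices \cite{Ha22}, which was proved by S.~Belinschi and M.~Capitaine \cite{BC22} and, in the unitary case, by C.~Bordenave and B.~Collins \cite{BoC23}. The same method settled the coarseness conjecture of Hayes and S.~Popa for free group factors \cite{HJK25}.

For a general free product $M=M_1*M_2$, the analogue of strong solidity was established by A.~Ioana \cite[Corollary 1.7]{Io15}: the normalizer of a diffuse amenable subalgebra generates an algebra which is amenable or has a corner embedding into $M_1$ or $M_2$. This was extended to arbitrary amalgams by S.~Vaes \cite{Va14}. There are also absorption theorems for subalgebras which meet one of the $M_i$ diffusely \cite{Ho15,BH18,HJNS21}; see \cite{ACFI26} for recent work on hyperbolic groups. These results do not determine the algebra generated by two amenable subalgebras whose intersection is diffuse but is neither regular in them nor located in one of the $M_i$.

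The purpose of this paper is to answer this question. We do so by locating all subalgebras $P\subset M$ whose \emph{$1$-bounded entropy} $h(P:M)$, in the sense of \cite{Ju07,Ha18}, vanishes. This class contains the amenable subalgebras. It is closed under joins with diffuse intersection, under increasing unions, and under passing from a diffuse algebra to its normalizer or to much larger variants of the normalizer.

\begin{theorem}\label{main}
Let $M_1$ and $M_2$ be Connes embeddable tracial von Neumann algebras with a common finite dimensional subalgebra $B$ on which their traces agree. Put $M=M_1*_BM_2$, and let $P\subset M$ be a von Neumann subalgebra with $h(P:M)\leqslant 0$.

Then there are projections $p_0,p_1,p_2\in\mathcal Z(P'\cap M)$ with sum $1$ such that
\begin{enumerate}
\item $Pp_0$ is amenable, and
\item $Pp_1\prec^s_MM_1$ and $Pp_2\prec^s_MM_2$.
\end{enumerate}
If moreover $B=\C1$, the $M_i$ are II$_1$ factors and $P$ is diffuse, then $u_iPp_iu_i^*\subset M_i$ for some unitaries $u_1,u_2\in M$.
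\end{theorem}

Here $\prec^s$ denotes the strong form of Popa's intertwining (see Section \ref{inter}). Apart from embeddability, nothing is assumed about $M_1$ and $M_2$. Thus the theorem covers $L(\Gamma_1*_\Lambda\Gamma_2)$ whenever $\Lambda$ is finite and $\Gamma_1,\Gamma_2$ are hyperlinear, for instance $L(SL_3(\mathbb Z)*\mathbb Z)$. For $M_1=M_2=L(\mathbb Z)$ it is the theorem of Hayes mentioned above.

Our first application is the relative form of the Peterson--Thom and coarseness conjectures.

\begin{corollary}\label{PT}
Let $M=M_1*_BM_2$ be as in Theorem \ref{main}. Let $A\subset M$ be an amenable von Neumann subalgebra such that $A\nprec_MM_1$ and $A\nprec_MM_2$.

Then $A$ is contained in a unique maximal amenable von Neumann subalgebra $Q\subset M$. Moreover, the $Q$-$Q$ bimodule $L^2(M)\ominus L^2(Q)$ is contained in a multiple of $L^2(Q)\otimes L^2(Q)$.
\end{corollary}

Strong solidity is preserved by free products \cite[Theorem 1.8]{Io15}. We obtain the corresponding statement for the Peterson--Thom property.

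\begin{corollary}\label{closed}
If $M_1$ and $M_2$ are Connes embeddable II$_1$ factors with the Peterson--Thom property, then $M_1*M_2$ has the Peterson--Thom property.
\end{corollary}

Finally, Theorem \ref{main} gives uniqueness of free product decompositions.

\begin{corollary}\label{kurosh}
Let $M_1,\dots,M_m$ and $N_1,\dots,N_n$ be non-amenable Connes embeddable II$_1$ factors with $h(M_i:M_i)=h(N_j:N_j)=0$ for all $i,j$. Assume that $M_1*\dots*M_m=N_1*\dots*N_n$.

Then $m=n$ and, after a permutation of the indices, $M_i$ is unitarily conjugate to $N_i$ for every $i$.
\end{corollary}

Theorems of this kind were proved in \cite{Oz06,IPP08,Pe09,HU16} under assumptions such as non-primeness, relative property (T), property $\Gamma$ or the existence of a Cartan subalgebra. Corollary \ref{kurosh} also applies to $L(\Lambda_1*_\Sigma\Lambda_2)$, whenever this is a non-amenable factor, $\Lambda_1,\Lambda_2$ are amenable and $\Sigma$ is infinite. When $\Sigma$ is almost malnormal in both groups, as in $(\mathbb Z/2\mathbb Z\wr\mathbb Z)*_{\mathbb Z}(\mathbb Z/2\mathbb Z\wr\mathbb Z)$, these factors are strongly solid by \cite[Theorem 1.8]{Io15}.

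Neither hypothesis of Theorem \ref{main} can be omitted. If $M$ is not Connes embeddable, then $h(M:M)=-\infty$. If $B$ is allowed to be diffuse, then $P=M=L^\infty(X)\rtimes\mathbb F_2$, for a free ergodic action, is a counterexample. Corollaries \ref{PT} and \ref{closed} make sense without embeddability, but we are not able to prove them in that generality. In particular, our results do not subsume the normalizer theorems of \cite{Io15,Va14}, and they have no bearing on the uniqueness of Cartan subalgebras.

\vskip 0.1in
\noindent{\bf Comments on the proofs.}
We embed $M$ into $\tilde D=D*W^*(s)$, where $D$ is a copy of $M$ and $s$ is semicircular. The embedding leaves $M_1$ in place and conjugates $M_2$ by a free unitary, as in the deformation of \cite{IPP08}. The main step is to show that every $P\subset\tilde D$ with $h(P:\tilde D)\leqslant 0$ is amenable \emph{relative to $D$}. A result from \cite{Io15} then finishes the proof.

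To this end we approximate $D$ by $k\times k$ matrices and replace $s$ by a Gaussian matrix of much larger size. We use the concentration argument of \cite{HJNS21,Ha22}, with constants independent of $k$. It shows that two independent models are almost unitarily conjugate on $P$. By \cite{BC22}, for each $k$ the conjugating unitaries define a state on a minimal tensor product. For free group factors this already yields amenability. In our setting the minimal norm is lost as $k\to\infty$, and it has to be, since $P$ might be the non-amenable algebra $D$.

The new point is that something does survive the limit. A state on a minimal tensor product extends to a Toeplitz algebra, in which the semicircular element is a sum $L+L^*$. The relation $L^*dL=\tau(d)$ passes to the limit. We show that any bimodule carrying such an operator is automatically normal over $D$, and we use the Poisson kernel of G.~Popescu \cite{Pp99} to move its almost central vectors into a bimodule induced from $D$. No exactness or local reflexivity of $D$ is needed.

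\vskip 0.1in
\noindent{\bf Organization of the paper.}
Section 2 collects the tools we use. Section 3 constructs the embedding of $M$ into $\tilde D$. Section 4 contains the criterion for relative amenability, and Section 5 verifies it for subalgebras of zero entropy. The results stated above are proved in Section 6.

\section{Preliminaries}

Tracial von Neumann algebras are assumed separable, with the exception of ultraproducts. Subalgebras are unital unless they are written as subalgebras of a corner. We denote by $\tr$ the normalized trace of $\Mat_N=\Mat_N(\C)$. For a tuple $x=(x_1,\dots,x_r)$ we put $\|x\|_2=(\sum_j\|x_j\|_2^2)^{1/2}$, and we use the same convention for tuples of vectors.

We fix a free ultrafilter $\omega$ on $\mathbb N$. An algebra is \emph{Connes embeddable} if it has a trace preserving embedding into $\prod_{k\to\omega}\Mat_k$. This property is preserved by free products amalgamated over a hyperfinite subalgebra \cite{BDJ08}.

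\subsection{Intertwining-by-bimodules}\label{inter}
Let $P\subset pMp$ and $Q\subset M$ be von Neumann subalgebras. By \cite[Theorem 2.1 and Corollary 2.3]{Po06}, the following conditions are equivalent.
\begin{itemize}
\item There are projections $q\in P$ and $r\in Q$, a normal unital $*$-homomorphism $\phi:qPq\to rQr$ and a non-zero partial isometry $v\in rMq$ with $\phi(x)v=vx$ for all $x\in qPq$.
\item No sequence $v_m\in\mathcal U(P)$ satisfies $\|E_Q(av_mb)\|_2\to0$ for all $a,b\in M$.
\end{itemize}
In this case we write $P\prec_MQ$. We write $P\prec^s_MQ$ if $Pp'\prec_MQ$ for every non-zero projection $p'\in P'\cap pMp$. If $P\prec_MQ$, then $Pz\prec_M^sQ$ for some non-zero projection $z\in\mathcal Z(P'\cap pMp)$ \cite[Lemma 2.4]{DHI19}.

\subsection{Relative amenability}
Following \cite{OP10}, we say that $P\subset pMp$ is \emph{amenable relative to $Q$} if $p\langle M,e_Q\rangle p$ has a $P$-central state whose restriction to $pMp$ is the normalized trace. Compressing the state shows that the same then holds for $Pp'$, for every non-zero projection $p'\in P'\cap pMp$. Amenability relative to $\C1$ is ordinary amenability.

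\subsection{Subalgebras of amalgamated free products}
Let $M=M_1*_BM_2$. We write $L^2(M)=\bigoplus_{n\geqslant0}\cH_n$, where $\cH_0=L^2(B)$ and $\cH_n$ is the closed span of the alternating words of length $n$ in $M_1\ominus B$ and $M_2\ominus B$. Let $e_n$ be the projection onto $\cH_n$.

\begin{theorem}[\cite{IPP08,Io15}]\label{afp}
Let $Q\subset pMp$ be a von Neumann subalgebra.
\begin{enumerate}
\item If $Q\nprec_MM_1$ and $Q\nprec_MM_2$, then there are $v_m\in\mathcal U(Q)$ such that $\lim_m\|e_n(v_m)\|_2=0$ for every $n$.
\item If $Q$ is amenable relative to $M_1$, then $Q$ is amenable relative to $B$ or $Q\prec_MM_1$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 3.1]{IPP08}, in the form given by \cite[Theorem 2.11]{Io15} and the formula for $\tau(\theta_t(x)x^*)$ which follows it. Part (2) is contained in \cite[Corollary 2.12]{Io15}.

\subsection{$1$-bounded entropy}
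For $Z,Z'\in\Mat_N^r$, put
$$d(Z,Z')=\min_{w\in\mathcal U(\Mat_N)}\|wZw^*-Z'\|_2.$$
Let $x$ and $y$ be finite tuples of self-adjoint contractions in $M$. We denote by $\Gamma_N(x:y;m,\gamma)$ the set of tuples $Z$ of self-adjoint contractions in $\Mat_N$ with the following property: for some tuple $Z'$ of self-adjoint contractions, the moments of $(Z,Z')$ of degree at most $m$ are within $\gamma$ of those of $(x,y)$.

The entropy $h(P:M)$ is the exponential growth rate of the $d$-covering numbers of these sets \cite{Ha18}. In the main argument we only use the following consequence of the definition. If $h(P:M)\leqslant0$, then:
\begin{enumerate}
\item[(Z)] For every finite tuple $x$ of self-adjoint contractions in $P$ and all $\eps,\eta>0$, there are $y,m,\gamma$ such that, for all large $N$, the set $\Gamma_N(x:y;m,\gamma)$ is covered by at most $e^{\eta N^2}$ balls of $d$-radius $\eps$.
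\end{enumerate}

For a diffuse $Q\subset M$, the \emph{anticoarse space} $L^2_\dagger(Q\subset M)$ is the intersection of the kernels of all bounded $Q$-$Q$ bimodular maps $L^2(M)\to L^2(Q)\otimes L^2(Q)$. It contains $Q$ and its normalizer. We denote by $W^*_\dagger(Q\subset M)$ the smallest von Neumann subalgebra of $M$ whose $L^2$-space contains it. The following facts are proved in \cite{Ha18}; see also \cite[Section 2]{HJK25}.
\begin{enumerate}
\item[(E1)] If $P\subset M\subset\tilde M$, then $h(P:\tilde M)\leqslant h(P:M)$.
\item[(E2)] If $P$ is amenable, then $h(P:M)\leqslant0$.
\item[(E3)] If $P_1\cap P_2$ is diffuse, then $h(P_1\vee P_2:M)\leqslant h(P_1:M)+h(P_2:M)$.
\item[(E4)] If $(P_i)$ is an increasing family of diffuse subalgebras, then $h(\bigvee_iP_i:M)=\sup_ih(P_i:M)$.
\item[(E5)] If $Q$ is diffuse, then $h(W^*_\dagger(Q\subset M):M)=h(Q:M)$.
\end{enumerate}

\subsection{Toeplitz operators and Wick words}\label{wick}
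Let $(D,\tau)$ be a tracial von Neumann algebra. Put $\cF_n=L^2(D)^{\otimes(n+1)}$, $\cF=\bigoplus_{n\geqslant0}\cF_n$ and $\Omega=1\in\cF_0$. Let $D$ act on the first tensor factor, and define $\ell\zeta=1\otimes\zeta$. Then $\ell^*d\ell=\tau(d)1$ for $d\in D$. We set
$$s=\ell+\ell^*,\qquad \tilde D=W^*(D,s).$$
The vector state of $\Omega$ is a faithful trace on $\tilde D$, the element $s$ is semicircular, $\tilde D=D*W^*(s)$, and $L^2(\tilde D)=\cF$ (see \cite{Sh99}). Left and right multiplication by $D$ preserve each $\cF_n$. Left and right multiplication by $s$ map $\cF_n$ into $\cF_{n-1}\oplus\cF_{n+1}$.

Now let $A$ be a unital C$^*$-algebra with a tracial state $\tau$. Let $A\langle S\rangle$ be the $*$-algebra of non-commutative polynomials in a self-adjoint variable $S$ with coefficients in $A$. The \emph{Wick words} in $A\langle S\rangle$ are defined by $W(a_0)=a_0$ and
$$W(a_0,\dots,a_n)=a_0\big(S\,W(a_1,\dots,a_n)-\tau(a_1)W(a_2,\dots,a_n)\big),$$
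where the last term is omitted if $n=1$. Their span contains $1$ and is stable under left multiplication by $A$ and by $S$. Hence they span $A\langle S\rangle$.

A \emph{Toeplitz pair} on a Hilbert space $\cH$ consists of a unital representation of $A$ and an operator $L$ such that $L^*aL=\tau(a)1$ for all $a\in A$. It gives a representation of $A\langle S\rangle$ in which $S$ acts as $L+L^*$. By induction on $n$, in this representation we have
\begin{equation}\label{wickformula}
W(a_0,\dots,a_n)=\sum_{j=0}^n a_0La_1\cdots La_j\,L^*a_{j+1}\cdots L^*a_n.
\end{equation}
The $j$-th monomial contains $j$ copies of $L$, followed by $n-j$ copies of $L^*$. Monomials of this form span the $*$-algebra generated by $A$ and $L$.

For the pair $(D,\ell)$, formula \eqref{wickformula} shows that $\tau(W(d_0,\dots,d_n))=0$ if $n\geqslant1$.

\subsection{Gaussian matrices}
A \emph{GUE matrix} of size $N$ is a random self-adjoint $X\in\Mat_N$ with density proportional to $\exp(-N^2\|X\|_2^2/2)$. If a real function $F$ is $C$-Lipschitz for $\|\cdot\|_2$, then Gaussian concentration \cite{Le01} gives, for $t>0$ and either sign,
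\begin{equation}\label{conc}
\mathbb P\big(\pm(F(X)-\mathbb EF(X))\geqslant t\big)\leqslant\exp(-N^2t^2/2C^2).
\end{equation}
Independent GUE matrices converge almost surely in moments to a free semicircular family \cite{Vo91}. We also need the following much deeper result.

\begin{theorem}[\cite{BC22}; see also \cite{CGV24}]\label{strong}
Let $X_\alpha,Y_\alpha$, for $\alpha$ in a finite set, be independent GUE matrices of size $n$. Let $(s_\alpha)$ be a free semicircular family. Then almost surely, for every non-commutative polynomial $f$ with matrix coefficients,
$$\lim_{n\to\infty}\|f(X_\alpha\otimes1,1\otimes Y_\alpha)\|=\|f(s_\alpha\otimes1,1\otimes s_\alpha)\|_{\min}.$$
\end{theorem}

The case of matrix coefficients follows from the scalar case, since injective $*$-homomorphisms of C$^*$-algebras are completely isometric.

\section{A conjugacy result for amalgamated free products}

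Let $M=M_1*_BM_2$ with $B$ finite dimensional. In this section we apply the construction of Section \ref{wick} to $D=M$. We use two letters because we will define a second copy of $M$ inside $\tilde D$.

\begin{theorem}\label{embed}
There is a trace preserving embedding $\iota:M\to\tilde D$ with the following property. If $Q\subset pMp$ is a von Neumann subalgebra and $\iota(Q)\prec_{\tilde D}D$, then $Q\prec_MM_1$ or $Q\prec_MM_2$.
\end{theorem}

\begin{proof}
Choose matrix units $(e^j_{ab})$ for the simple summands of $B$, and put
$$\ell_B=\sum_{j,a}\tau(e^j_{11})^{-1/2}\,e^j_{a1}\,\ell\,e^j_{1a}.$$
This operator commutes with $B$ and maps $\cF_n$ into $\cF_{n+1}$. For $d\in D$ we have
$$\ell_B^*\,d\,\ell_B=\sum_{j,a,b}\tau(e^j_{11})^{-1}\tau(de^j_{ba})\,e^j_{ab}=E_B(d).$$
In particular, $\ell_B$ is an isometry. The element $X=\ell_B+\ell_B^*$ belongs to $\tilde D\cap B'$; it is a $B$-valued semicircular element in the sense of \cite{Sh99}.

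Let $(U_j)_{j\geqslant0}$ be the monic orthogonal polynomials of the semicircle law $\sigma$ on $[-2,2]$. Their three term recurrence gives $U_j(X)=\sum_{i=0}^j\ell_B^i(\ell_B^*)^{j-i}$. Choose a continuous $f:[-2,2]\to\mathbb T$ with $\int f\,d\sigma=0$, and define the unitary $u=f(X)\in\tilde D\cap B'$.

\vskip 0.05in
\noindent{\bf Claim.} Let $m\geqslant1$, $d_0,d_m\in D$, $d_1,\dots,d_{m-1}\in D\ominus B$ and $k_1,\dots,k_m\in\{\pm1\}$. Then
$$d_0u^{k_1}d_1\cdots u^{k_m}d_m\Omega\in\bigoplus_{n\geqslant m}\cF_n.$$

\noindent\emph{Proof of the claim.} Both $f$ and $\bar f$ are uniform limits of linear combinations of the $U_j$ with $j\geqslant1$. So we may replace each $u^{k_i}$ by some $U_{j_i}(X)$ with $j_i\geqslant1$. We have $\ell_B^*\cF_0=0$ and $\ell_B^*d_i\ell_B=0$ for $0<i<m$. Working from the right, the vector therefore equals $d_0\ell_B^{j_1}d_1\cdots\ell_B^{j_m}d_m\Omega$, which lies in $\cF_{j_1+\dots+j_m}$.\hfill$\square$

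\vskip 0.05in
Define $\iota(x)=x$ for $x\in M_1$ and $\iota(y)=uyu^*$ for $y\in M_2$. These maps agree on $B$, so they define a $*$-homomorphism on the algebraic amalgamated free product. Consider an alternating word of length $n$ with $l\geqslant1$ letters from $M_2\ominus B$. Its image has the form in the claim, with $m=2l\geqslant n-1$, and in particular has trace zero. Hence $\iota$ preserves the trace and extends to $M$. Moreover,
\begin{equation}\label{degree}
\iota(\cH_n)\subset\bigoplus_{m\geqslant n-1}\cF_m\qquad\text{for all }n\geqslant1.
\end{equation}

Assume that $Q\nprec_MM_1$ and $Q\nprec_MM_2$, and take $v_m\in\mathcal U(Q)$ as in Theorem \ref{afp}(1). Let $a,b\in\tilde D$ be polynomials in $D$ and $s$, of degree at most $r$ in $s$. Then $a\cF_nb\perp\cF_0$ for $n>2r$. By \eqref{degree},
$$\|E_D(a\iota(v_m)b)\|_2\leqslant\|a\|\,\|b\|\sum_{n\leqslant2r+1}\|e_n(v_m)\|_2\longrightarrow0.$$
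By Kaplansky's density theorem the left side tends to $0$ for all $a,b\in\tilde D$. Thus $\iota(Q)\nprec_{\tilde D}D$.
\end{proof}

\section{Relative amenability and Toeplitz operators}

Let $(D,\tau)$ be an arbitrary tracial von Neumann algebra. Let $\pi:A\to D$ be a surjective unital $*$-homomorphism from a C$^*$-algebra, and equip $A$ with the tracial state $\tau\circ\pi$. For $p\in A\langle S\rangle$, let $\bar p\in\tilde D$ be obtained by applying $\pi$ to the coefficients and replacing $S$ by $s$. The elements $\bar p$ form a weakly dense $*$-subalgebra of $\tilde D$.

\begin{definition}\label{toeplitz}
A \emph{Toeplitz bimodule} for $\pi$ is a Hilbert space $\cH$ equipped with
\begin{itemize}
\item a Toeplitz pair $(A,L)$, which defines a left action of $A\langle S\rangle$;
\item a right $*$-action of $A\langle S\rangle$ by bounded operators commuting with $A$, $L$ and $L^*$;
\item a vector $\xi$ such that $\langle p\xi,\xi\rangle=\langle\xi p,\xi\rangle=\tau(\bar p)$ for all $p\in A\langle S\rangle$.
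\end{itemize}
\end{definition}

We do not require that the actions factor through $\pi$, nor that they be normal. The main result of this section is the following criterion.

\begin{theorem}\label{criterion}
Let $P\subset\tilde D$ be a von Neumann subalgebra. Assume that for every finite tuple $x$ of self-adjoint contractions in $P$ and every $\eps>0$, there are a tuple $p$ in $A\langle S\rangle$ and a Toeplitz bimodule $(\cH,L,\xi)$ such that
$$\|\bar p-x\|_2\leqslant\eps\qquad\text{and}\qquad\|p\xi-\xi p\|\leqslant8\eps.$$
Then $P$ is amenable relative to $D$ inside $\tilde D$.
\end{theorem}

We need two lemmas. The first shows that normality is automatic.

\begin{lemma}\label{normal}
Let $(\cH,L,\xi)$ be a Toeplitz bimodule, and let $\mathcal T$ be the $*$-algebra generated by $A$ and $L$. Assume that the vectors $T\xi p$, with $T\in\mathcal T$ and $p\in A\langle S\rangle$, span a dense subspace of $\cH$.

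Then $A$ acts on the left through a normal representation of $D$, and $A\langle S\rangle$ acts on the right through a normal right action of $\tilde D$.
\end{lemma}

\begin{proof}
For $T\in\mathcal T$ we have $\|T\xi p\|\leqslant\|T\|\,\|\bar p\|_2$. So $\bar p\mapsto T\xi p$ extends to a bounded right modular map $L^2(\tilde D)\to\cH$. The ranges of these maps span a dense subspace. By polar decomposition, the right module $\cH$ embeds into a multiple of $L^2(\tilde D)$. This proves the second assertion.

Let $\mathcal N\subset\cH$ be the largest left $A$-submodule which embeds into a multiple of $L^2(D)$. It is invariant under the commutant of $A$, and hence under the right action. It contains every vector $\zeta$ for which $a\mapsto\langle a\zeta,\zeta\rangle$ is the composition of $\pi$ with a normal functional on $D$. There are two sources of such vectors. For $\eta\in\cH$ and $p\in A\langle S\rangle$ we have
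$$\langle aL\eta,L\eta\rangle=\tau(\pi(a))\|\eta\|^2\qquad\text{and}\qquad\langle ap\xi,p\xi\rangle=\tau(\bar p^*\pi(a)\bar p).$$
Thus $AL\cH\subset\mathcal N$ and $A\langle S\rangle\xi\subset\mathcal N$.

The algebra $\mathcal T$ is spanned by the monomials occurring in \eqref{wickformula}. Those with $j\geqslant1$ have range in $AL\cH\subset\mathcal N$. The monomial with $j=0$ equals $W(a_0,\dots,a_n)$ minus a sum of monomials with $j\geqslant1$, so it also maps $\xi$ into $\mathcal N$. Therefore $\mathcal T\xi\subset\mathcal N$, and hence $\mathcal N=\cH$.
\end{proof}

Next, let $(D,L)$ be a Toeplitz pair on $\cH$ for which the representation of $D$ is normal. Consider the induced module
$$\cK=L^2(\tilde D)\otimes_D\cH=\bigoplus_{n\geqslant0}L^2(D)^{\otimes n}\otimes\cH.$$
Here $D$ acts on the first tensor factor, which is $\cH$ when $n=0$, and $\ell$ acts by $\zeta\mapsto1\otimes\zeta$. The algebra $\langle\tilde D,e_D\rangle$, and in particular $\tilde D$, acts normally on $\cK$. The isometry in the next lemma is the Poisson kernel of \cite{Pp99}, with coefficients in $D$.

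\begin{lemma}\label{poisson}
For $0<z<1$ there is an isometry $V_z:\cH\to\cK$ such that
\begin{enumerate}
\item $V_zb=(1\otimes b)V_z$ for every $b\in\mathbb B(\cH)$ which commutes with $D$, $L$ and $L^*$;
\item $V_z^*\,W(d_0,\dots,d_n)\,V_z=z^n\,W(d_0,\dots,d_n)$ for all $d_0,\dots,d_n\in D$.
\end{enumerate}
In (2), the Wick word is evaluated at $\ell+\ell^*$ on the left and at $L+L^*$ on the right.
\end{lemma}

\begin{proof}
The Toeplitz relation shows that $R(d\otimes\eta)=dL\eta$ defines a left $D$-modular isometry $R:L^2(D)\otimes\cH\to\cH$. Define $D$-modular isometries $R_n:L^2(D)^{\otimes n}\otimes\cH\to\cH$ by $R_0=1$ and
$$R_{n+1}=R(1\otimes R_n)=R_n(1^{\otimes n}\otimes R).$$
The operator $\Delta=(1-z^2RR^*)^{1/2}$ commutes with $D$. Put
$$V_z\eta=\bigoplus_{n\geqslant0}z^n(1^{\otimes n}\otimes\Delta)R_n^*\eta.$$
Then
$$\|V_z\eta\|^2=\sum_{n\geqslant0}\big(z^{2n}\|R_n^*\eta\|^2-z^{2n+2}\|R_{n+1}^*\eta\|^2\big)=\|\eta\|^2.$$
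An operator $b$ as in (1) satisfies $bR=R(1\otimes b)$, and so does $b^*$. This gives (1).

The isometry $V_z$ is $D$-modular. Since $R_{n+1}(1\otimes\zeta)=LR_n\zeta$, we also have $\ell^*V_z=zV_zL^*$, and thus $V_z^*\ell=zLV_z^*$. Applying these two identities to each monomial in \eqref{wickformula} proves (2).
\end{proof}

\noindent\emph{Proof of Theorem \ref{criterion}.}
Fix $x$ and $\eps$, and let $p$ and $(\cH,L,\xi)$ be as in the hypothesis. After passing to the closed span of $\mathcal T\xi A\langle S\rangle$, we may apply Lemma \ref{normal}. Then $\cK=L^2(\tilde D)\otimes_D\cH$ is a $\tilde D$-$\tilde D$ bimodule. Put $\xi_z=V_z\xi$. By Lemma \ref{poisson}(1), $V_z$ is right $\tilde D$-modular, so $\|\xi_zy\|=\|y\|_2$ for $y\in\tilde D$.

If $W=W(a_0,\dots,a_n)$ is a Wick word, then Lemma \ref{poisson}(2) gives
$$\langle\overline W\xi_z,\xi_z\rangle=z^n\langle W\xi,\xi\rangle=z^n\tau(\overline W)=\tau(\overline W),$$
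because $\tau(\overline W)=0$ for $n\geqslant1$. By normality, $\langle y\xi_z,\xi_z\rangle=\tau(y)$ for all $y\in\tilde D$.

Write each $p_j$ as a linear combination of Wick words. Lemma \ref{poisson}(2) shows that $V_z^*\bar p_jV_z$ converges in norm to the left action of $p_j$ on $\cH$, as $z\to1$. Therefore
$$\|\bar p_j\xi_z-\xi_z\bar p_j\|^2=2\|\bar p_j\|_2^2-2\operatorname{Re}\langle V_z^*\bar p_jV_z\xi,\xi p_j\rangle\longrightarrow\|p_j\xi-\xi p_j\|^2.$$
Since $\xi_z$ is tracial on both sides and $\|\bar p-x\|_2\leqslant\eps$, we get $\|x\xi_z-\xi_zx\|\leqslant11\eps$ for $z$ close to $1$.

For such $z$, define a state on $\langle\tilde D,e_D\rangle$ by $\varphi(T)=\langle T\xi_z,\xi_z\rangle$. It restricts to $\tau$ on $\tilde D$. Since $T$ commutes with the right action, we have $|\varphi(x_jT-Tx_j)|\leqslant22\eps\|T\|$ for all $j$ and $T$. Let the tuple $x$ increase and let $\eps\to0$. Any weak$^*$ limit point of these states is $P$-central and restricts to $\tau$ on $\tilde D$.\hfill$\square$

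\section{Relative amenability and subalgebras of zero entropy}

In this section we prove the following.

\begin{theorem}\label{relative}
Let $(D,\tau)$ be a Connes embeddable tracial von Neumann algebra, and let $P\subset\tilde D=D*W^*(s)$ be a von Neumann subalgebra with $h(P:\tilde D)\leqslant0$.

Then $P$ is amenable relative to $D$ inside $\tilde D$.
\end{theorem}

We start by describing the random models. Fix a trace preserving embedding $D\subset\prod_{k\to\omega}\Mat_k$. Let $A$ be the C$^*$-algebra of bounded sequences $a=(a^{(k)})_k$, with $a^{(k)}\in\Mat_k$, which represent elements of $D$. Let $\pi:A\to D$ be the quotient map. For $p\in A\langle S\rangle$, let $p^{(k)}\in\Mat_k\langle S\rangle$ be obtained by taking the $k$-th entry of every coefficient.

Fix $k$. Let $(h_\alpha)_{\alpha=1}^{k^2}$ be a basis of $\Mat_k$ consisting of self-adjoint matrices, orthonormal for the non-normalized trace $\Tr$. Then $\sum_\alpha h_\alpha ah_\alpha=\Tr(a)1$ for $a\in\Mat_k$. Let $\ell_\alpha$ be the left creation operators on the full Fock space of $\C^{k^2}$, and let $s_\alpha=\ell_\alpha+\ell_\alpha^*$. Define
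$$\mathcal C_k=\Mat_k\otimes C^*(s_\alpha)\ \subset\ \mathcal T_k=\Mat_k\otimes C^*(\ell_\alpha),\qquad L_k=k^{-1/2}\sum_\alpha h_\alpha\otimes\ell_\alpha,$$
and put $S_k=L_k+L_k^*\in\mathcal C_k$. For $a\in\Mat_k$ we have
\begin{equation}\label{Lk}
L_k^*aL_k=\tr(a)1.
\end{equation}
Let $\phi_k$ be the tensor product of $\tr$ and the vacuum state. It vanishes on the monomials in \eqref{wickformula} with $n\geqslant1$. So $\phi_k(p^{(k)}(S_k))$ is computed by expanding and using \eqref{Lk}. The result is a fixed polynomial in the traces of products of the coefficients, and the same polynomial computes $\tau(\bar p)$. Hence
\begin{equation}\label{limk}
\lim_{k\to\omega}\phi_k(p^{(k)}(S_k))=\tau(\bar p)\qquad\text{for all }p\in A\langle S\rangle.
\end{equation}

For $n\geqslant1$, let $X_\alpha$ be independent GUE matrices of size $n$. Then
$$X=k^{-1/2}\sum_\alpha h_\alpha\otimes X_\alpha\in\Mat_k\otimes\Mat_n$$
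is a GUE matrix of size $N=kn$. We identify $\Mat_k$ with $\Mat_k\otimes1\subset\Mat_N$. For fixed $k$, almost surely,
\begin{equation}\label{limn}
\lim_{n\to\infty}\tr(p^{(k)}(X))=\phi_k(p^{(k)}(S_k))\qquad\text{and}\qquad\lim_{n\to\infty}\|X\|=2.
\end{equation}

The next lemma is the concentration argument of \cite{HJNS21,Ha22}. What matters for us is that the constants do not depend on $k$.

\begin{lemma}\label{collapse}
Assume that $h(P:\tilde D)\leqslant0$. Let $x$ be a finite tuple of self-adjoint contractions in $P$, let $\eps>0$, and let $p$ be a tuple of self-adjoint elements of $A\langle S\rangle$ with $\|\bar p-x\|_2<\eps$.

Then there is $J\in\omega$ such that, for every $k\in J$ and for two independent copies $X,X'$ of the matrix above,
$$\lim_{n\to\infty}\mathbb P\big(d(p^{(k)}(X),p^{(k)}(X'))\leqslant8\eps\big)=1.$$
\end{lemma}

\begin{proof}
For $R>0$, let $\kappa_R$ be the nearest point retraction of $\mathbb R$ onto $[-R,R]$. Put $\hat X=\kappa_3(X)$. By \eqref{limn}, $\hat X=X$ with probability tending to $1$. The map $X\mapsto\hat X$ is $1$-Lipschitz for $\|\cdot\|_2$. Hence there is $C>0$, depending only on $p$, such that $X\mapsto p^{(k)}(\hat X)$ is $C$-Lipschitz for all $k$ and $n$.

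Put $\eta=\eps^2/4C^2$, and choose $y,m,\gamma$ by applying (Z) to $x,\eps,\eta$. By Kaplansky's density theorem there are tuples $q,q'$ of self-adjoint elements of $A\langle S\rangle$ such that
\begin{itemize}
\item $\bar q$ and $\bar q'$ consist of contractions;
\item the moments of $(\bar q,\bar q')$ of degree at most $m$ are within $\gamma/2$ of those of $(x,y)$;
\item $\|\bar q-\bar p\|_2<\eps$.
\end{itemize}
Let $Z=\kappa_1(q^{(k)}(\hat X))$ and $Z'=\kappa_1(q'^{(k)}(\hat X))$, where $\kappa_1$ is applied to each entry. The norms of $q^{(k)}(\hat X)$ and $q'^{(k)}(\hat X)$ are bounded independently of $k$ and $n$. So we may approximate $\kappa_1$ uniformly by polynomials and apply \eqref{limk} and \eqref{limn}. Since $\kappa_1$ fixes $\bar q$ and $\bar q'$, we obtain $J\in\omega$ with the following property. For every $k\in J$, with probability tending to $1$ as $n\to\infty$,
$$Z\in\Gamma_N(x:y;m,\gamma)\qquad\text{and}\qquad\|Z-p^{(k)}(\hat X)\|_2<\eps.$$

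Fix $k\in J$ and let $n$ be large. With probability at least $1/2$, the tuple $p^{(k)}(\hat X)$ lies in a union of at most $e^{\eta N^2}$ balls of $d$-radius $2\eps$. Hence there is a deterministic tuple $Z_n$ such that the $C$-Lipschitz function $F(X)=d(p^{(k)}(\hat X),Z_n)$ satisfies
$$\mathbb P(F\leqslant2\eps)\geqslant\tfrac12e^{-\eta N^2}.$$
If $\mathbb EF>3\eps$, then \eqref{conc} bounds the left side by $e^{-2\eta N^2}$, which is impossible for large $n$. Thus $\mathbb EF\leqslant3\eps$. Using \eqref{conc} again, $\mathbb P(F\leqslant4\eps)\to1$. The same holds for $X'$, and the triangle inequality finishes the proof.
\end{proof}

\noindent\emph{Proof of Theorem \ref{relative}.}
Let $x,\eps,p$ and $J$ be as in Lemma \ref{collapse}. By Theorem \ref{criterion}, it suffices to construct a Toeplitz bimodule with $\|p\xi-\xi p\|\leqslant8\eps$.

Fix $k\in J$. Let $\mathcal E=\Mat_k\otimes\C\langle t_\alpha\rangle$ be the $*$-algebra of polynomials with coefficients in $\Mat_k$ in $k^2$ self-adjoint variables. For $a\in\mathcal E$, write $a(X)$ and $a(X')$ for its evaluations at $(X_\alpha)$ and $(X'_\alpha)$. Then $\mathcal E\odot\mathcal E^{\rm op}$ acts on $L^2(\Mat_N)$ by
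$$\rho_n(a\otimes b^{\rm op})\zeta=a(X)\,\zeta\,b(X').$$
Under the identification $L^2(\Mat_N)=\C^N\otimes\C^N$, this operator is $a(X)\otimes b(X')^{T}$. It is a polynomial with coefficients in $\Mat_k\otimes\Mat_k$ in the matrices $X_\alpha\otimes1$ and $1\otimes(X'_\alpha)^T$.

The transposes $(X'_\alpha)^T$ are again independent GUE matrices. Also, $\mathcal C_k^{\rm op}\cong\mathcal C_k$ through the transpose on $\Mat_k$ and the anti-automorphism which fixes every $s_\alpha$. Thus Theorem \ref{strong} shows that, almost surely,
\begin{equation}\label{minnorm}
\lim_{n\to\infty}\|\rho_n(f)\|=\|f\|_{\mathcal C_k\otimes_{\min}\mathcal C_k^{\rm op}}\qquad\text{for all }f\in\mathcal E\odot\mathcal E^{\rm op}.
\end{equation}
By Lemma \ref{collapse}, we can fix a realization of the random matrices for which \eqref{limn} holds for both $X$ and $X'$, \eqref{minnorm} holds, and for infinitely many $n$ there is a unitary $w_n\in\Mat_N$ with
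$$\|p^{(k)}(X)w_n-w_np^{(k)}(X')\|_2\leqslant8\eps.$$

Take a limit of $f\mapsto\langle\rho_n(f)w_n,w_n\rangle$ along a free ultrafilter on this set of $n$. By \eqref{minnorm}, it defines a state $\psi_k$ on $\mathcal C_k\otimes_{\min}\mathcal C_k^{\rm op}$. Since the $w_n$ are unitaries, \eqref{limn} shows that both marginals of $\psi_k$ are given by $\phi_k$ on polynomials in $\Mat_k$ and $S_k$.

We now use the inclusion
$$\mathcal C_k\otimes_{\min}\mathcal C_k^{\rm op}\subset\mathcal T_k\otimes_{\min}\mathcal C_k^{\rm op}$$
to extend $\psi_k$ to a state on the larger algebra. Its GNS construction is a Hilbert space $\cH_k$ with a unit vector $\xi_k$, a left action of $\mathcal T_k$ and a commuting right action of $\mathcal C_k$. For every $q\in A\langle S\rangle$ we have
\begin{equation}\label{marginals}
\langle q^{(k)}(S_k)\xi_k,\xi_k\rangle=\langle\xi_kq^{(k)}(S_k),\xi_k\rangle=\phi_k(q^{(k)}(S_k)),
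\end{equation}
and by the choice of $w_n$,
\begin{equation}\label{almost}
\|p^{(k)}(S_k)\xi_k-\xi_kp^{(k)}(S_k)\|\leqslant8\eps.
\end{equation}

Finally, let $\cH=\prod_{k\to\omega}\cH_k$ be the Hilbert space ultraproduct over $k\in J$, and put $\xi=(\xi_k)$ and $L=(L_k)$. Let $a\in A$ act on the left by $(a^{(k)})$, and let $q\in A\langle S\rangle$ act on the right by $(q^{(k)}(S_k))$. All of these sequences of operators are bounded. By \eqref{Lk}, $L^*aL=\tau(\pi(a))1$. By \eqref{marginals} and \eqref{limk}, the vector $\xi$ satisfies the last condition of Definition \ref{toeplitz}. So $(\cH,L,\xi)$ is a Toeplitz bimodule, and \eqref{almost} gives $\|p\xi-\xi p\|\leqslant8\eps$.\hfill$\square$

\section{Proofs of the main results}

We will use the following standard facts about a plain free product $M=M_1*\dots*M_m$. The $M_i$-$M_i$ bimodule $L^2(M)\ominus L^2(M_i)$ is a multiple of the coarse bimodule. So is the $M_j$-$M_i$ bimodule $L^2(M)$, for $j\neq i$. A coarse bimodule contains no non-zero vector which intertwines two normal embeddings of a diffuse algebra. Consequently, if $Q\subset qM_iq$ is diffuse, then:
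\begin{enumerate}
\item[(F1)] $Q'\cap qMq\subset M_i$.
\item[(F2)] If $q=1$ and $wQw^*\subset M_j$ for some $w\in\mathcal U(M)$, then $j=i$ and $w\in M_i$.
\end{enumerate}

The next lemma is proved by the argument of \cite[Theorem 5.1]{IPP08}, which we recall for completeness.

\begin{lemma}\label{conjugate}
Let $M=M_1*M_2$, where $M_1$ is a II$_1$ factor. If $Q\subset pMp$ is diffuse and $Q\prec^s_MM_1$, then $uQu^*\subset M_1$ for some $u\in\mathcal U(M)$.
\end{lemma}

\begin{proof}
Put $Q^c=Q'\cap pMp$ and $N=Q\vee Q^c$. Let $z\in\mathcal Z(N)$ be a non-zero projection, and note that $z\in Q^c$. Since $Qz\prec_MM_1$, we find $q\in Qz$, $r\in M_1$, $\phi$ and $v$ as in Section \ref{inter}. Then $e=v^*v\in qQ^c\subset Nz$. By (F1), $vv^*\in M_1$.

The algebra $vNv^*$ is generated by $\phi(qQq)vv^*$ and by $vQ^cv^*$, and the second algebra commutes with the first. Using (F1) again, we get $vNv^*\subset M_1$.

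After replacing $e$ by a non-zero subprojection in $N$, we may assume that its central support $z'\leqslant z$ is a finite sum of projections equivalent to $e$ in $N$. Since $M_1$ is a II$_1$ factor, we can then enlarge $v$ to a partial isometry $w\in M$ with $w^*w=z'$ and $wNw^*\subset M_1$.

By maximality, $p$ is a sum of central projections $z'$ of this kind. Multiplying the partial isometries on the left by unitaries of $M_1$, we can make their ranges orthogonal. Their sum extends to the required unitary.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By \cite{BDJ08}, $D=M$ is Connes embeddable. Let $\iota:M\to\tilde D$ be given by Theorem \ref{embed}. By (E1),
$$h(\iota(P):\tilde D)\leqslant h(P:M)\leqslant0.$$
Theorem \ref{relative} implies that $\iota(P)$ is amenable relative to $D$.

Let $p\in P'\cap M$ be a non-zero projection. Then $\iota(Pp)$ is also amenable relative to $D$. Apply Theorem \ref{afp}(2) to the plain free product $\tilde D=D*W^*(s)$. Either $Pp$ is amenable or $\iota(Pp)\prec_{\tilde D}D$. In the second case Theorem \ref{embed} gives $Pp\prec_MM_i$ for some $i\in\{1,2\}$.

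By Section \ref{inter}, every non-zero projection in $\mathcal Z(P'\cap M)$ therefore dominates a non-zero projection $z\in\mathcal Z(P'\cap M)$ such that $Pz$ is amenable, or $Pz\prec^s_MM_1$, or $Pz\prec^s_MM_2$. A maximal orthogonal family of such projections has sum $1$. Each of the three properties is preserved by orthogonal sums, so grouping the projections gives $p_0,p_1,p_2$. The last assertion follows from Lemma \ref{conjugate}.\hfill$\square$

\subsection{Proof of Corollary \ref{PT}}
Since $A\nprec_MM_1$, the algebra $A$ is diffuse. Let $Q$ be the von Neumann algebra generated by all amenable subalgebras of $M$ which contain $A$. By (E2), (E3) and (E4), we have $h(Q:M)\leqslant0$. By (E5), the algebra $P=W^*_\dagger(Q\subset M)$ also satisfies $h(P:M)\leqslant0$.

Apply Theorem \ref{main} to $P$. If $p_i\neq0$ for some $i\in\{1,2\}$, then $P\prec_MM_i$, and hence $A\prec_MM_i$. This is excluded, so $P$ is amenable. Since $A\subset Q\subset P$, the definition of $Q$ forces $P=Q$. Thus $Q$ is the largest amenable subalgebra containing $A$.

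Moreover, $L^2_\dagger(Q\subset M)\subset L^2(Q)$. So the bounded bimodular maps into $L^2(Q)\otimes L^2(Q)$ separate the points of $L^2(M)\ominus L^2(Q)$. By polar decomposition and a maximality argument, this bimodule embeds into a multiple of $L^2(Q)\otimes L^2(Q)$.\hfill$\square$

\subsection{Proof of Corollary \ref{closed}}
Let $Q_1,Q_2\subset M=M_1*M_2$ be amenable with diffuse intersection, and put $P=Q_1\vee Q_2$. By (E2) and (E3), $h(P:M)\leqslant0$. Take $p_0,p_1,p_2,u_1,u_2$ as in Theorem \ref{main}.

Fix $i\in\{1,2\}$ and put $r=u_ip_iu_i^*\in M_i$. Choose a diffuse abelian subalgebra $C$ of $(1-r)M_i(1-r)$, with $C=0$ if $r=1$. The algebras $u_iQ_1p_iu_i^*\oplus C$ and $u_iQ_2p_iu_i^*\oplus C$ are amenable subalgebras of $M_i$ with diffuse intersection. By hypothesis they generate an amenable algebra, so $Pp_i$ is amenable. Hence $P\subset Pp_0\oplus Pp_1\oplus Pp_2$ is amenable.\hfill$\square$

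\subsection{Proof of Corollary \ref{kurosh}}
Denote the common free product by $M$, and fix $i$. By (F1), $M_i'\cap M=\C1$. By (E1), $M_i$ has entropy at most $0$ in every tracial algebra which contains it.

If $n\geqslant2$, apply Theorem \ref{main} to the decomposition $M=N_1*(N_2*\dots*N_n)$. Since $M_i$ is non-amenable and irreducible, it can be unitarily conjugated into $N_1$ or into $N_2*\dots*N_n$. Repeating the argument in the second case, we find an index $\sigma(i)$ and a unitary $u_i\in M$ such that $u_iM_iu_i^*\subset N_{\sigma(i)}$.

By symmetry there are indices $\rho(j)$ and unitaries $v_j\in M$ with $v_jN_jv_j^*\subset M_{\rho(j)}$. Put $w=v_{\sigma(i)}u_i$. Then
$$wM_iw^*\subset v_{\sigma(i)}N_{\sigma(i)}v_{\sigma(i)}^*\subset M_{\rho(\sigma(i))}.$$
By (F2), $\rho(\sigma(i))=i$ and $w\in M_i$. Thus both inclusions are equalities, and $u_iM_iu_i^*=N_{\sigma(i)}$. The symmetric argument gives $\sigma\circ\rho=\mathrm{id}$, so $\sigma$ is a bijection.\hfill$\square$

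\end{document}
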